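\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem*{question}{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
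\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Li}{Li}

\title{\sffamily\bfseries Selmer ranks of prime twists and spin}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}
We don't know which ramified character corresponds to which Lagrangian, but since we are averaging over all the local characters, we don't need to.
\begin{flushright}
Z. Klagsbrun, B. Mazur and K. Rubin \cite{KMR2}
\end{flushright}
\end{quote}

\begin{abstract}
How often does the twist of an elliptic curve by a prime have a given $2$-Selmer rank? Friedlander, Iwaniec, Mazur and Rubin used the spin of prime ideals to study this question for certain curves over $\Q$ with cyclic cubic $2$-division field. We prove that the $2$-Selmer ranks of prime twists have natural densities for every elliptic curve over every number field. In the generic case, where the $2$-division field has Galois group $S_3$, we show that the Markov model of Klagsbrun--Mazur--Rubin gives the natural densities among twists with any fixed number of prime factors. All results are unconditional.
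\end{abstract}

\section{Introduction}
The Fermat cubic has the Weierstrass model
\[
E: y^2=x^3-432.
\]
Let $p\equiv1\bmod 24$ be a prime and let $E^p$ be the quadratic twist of $E$ by $p$. If $2$ is not a cube modulo $p$, a descent shows that $\Sel_2(E^p)=0$. For the remaining third of the primes, it shows only that $\Sel_2(E^p)$ is either $0$ or $(\Z/2\Z)^2$. How often does each case occur? This is an instance of the following problem, which lies behind \cite{FIMR} and comes up again in the introduction of \cite{KMR2}.

\begin{question}
Let $E$ be an elliptic curve and let $j\ge0$. Do the primes $p$ with $\dim\Sel_2(E^p)=j$ have a density, and if so, what is it?
\end{question}

For twists with many prime factors a great deal is known. Heath-Brown \cite{HB}, Swinnerton-Dyer \cite{SD} and Kane \cite{Kane} found the distribution of $2$-Selmer ranks for curves with full rational $2$-torsion, subject to mild conditions. Klagsbrun--Mazur--Rubin \cite{KMR2} treated generic curves by means of a Markov chain, with the twists arranged in a non-standard order called a fan. Smith \cite{Smith} obtained natural densities in great generality, also for higher Selmer groups. In all of these theorems the number of prime factors tends to infinity.

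For a single prime, the Chebotarev density theorem controls the rank except at certain primes that split completely in the $2$-division field; see Mazur--Rubin \cite{MR}. At such a prime the two ramified local twists give different ranks. The argument of \cite{KMR2} averages over both, but the global twist by $p$ selects one of them. Friedlander--Iwaniec--Mazur--Rubin \cite{FIMR} showed, for a class of curves over $\Q$ with cyclic cubic $2$-division field, that this selection is made by a spin symbol, and they proved that the symbol is equidistributed. For a generic curve the field has degree $6$, and there the spin estimates of \cite{FIMR,KM2} depend on a conjecture about short character sums.

We answer the question for all elliptic curves over all number fields. Let $E$ be an elliptic curve of discriminant $\Delta$ over a number field $k$. Let $\Sigma$ be a finite set of places containing the archimedean places, the places above $2$ and the places of bad reduction. Fix
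\[
\psi=(\psi_v)_{v\in\Sigma}\in\prod_{v\in\Sigma}k_v^\times/k_v^{\times2}.
\]
For $m\ge1$, let $\DD_m(\psi)$ be the set of $d\in k^\times/k^{\times2}$ that have image $\psi$ and have odd valuation at exactly $m$ primes outside $\Sigma$. We order $\DD_m(\psi)$ by the norm of the product of these primes, and all densities refer to this order.

\begin{theorem}\label{tExist}
Let $E$ be any elliptic curve over a number field $k$. For all $\psi$ and all $j\ge0$, the set
\[
\{d\in\DD_1(\psi):\dim\Sel_2(E^d)=j\}
\]
has a density in $\DD_1(\psi)$, and this density is rational. In particular, if $k=\Q$, the primes $p$ with $\dim\Sel_2(E^p)=j$ have a rational natural density.
\end{theorem}

For a generic curve the densities depend on just two invariants of $\psi$. Let $\Sel_\psi\subseteq H^1(k,E[2])$ consist of the classes that are unramified outside $\Sigma$ and lie in the Kummer image of $E^{\psi_v}(k_v)$ for each $v\in\Sigma$. Thus $\Sel_\psi=\Sel_2(E)$ if $\psi$ is trivial. Put
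\[
r(\psi)=\dim\Sel_\psi,\qquad \sgn(\psi)=\prod_{v\in\Sigma}(\Delta,\psi_v)_v,
\]
where $(\cdot,\cdot)_v$ is the Hilbert symbol. Write $\delta_r$ for the point mass at $r\in\Z_{\ge0}$. The Markov operator of \cite{KMR2} is defined by
\[
\bM\delta_r=(1-2^{-r})\delta_{r-1}+2^{-r}\delta_{r+1},
\]
and we set $\bP_\pm=\frac13\pm\frac12\bM+\frac16\bM^2$.

\begin{theorem}\label{tMarkov}
Suppose that $\Gal(k(E[2])/k)\cong S_3$. For every $m\ge1$ and every $\psi$, the distribution of $\dim\Sel_2(E^d)$ over $d\in\DD_m(\psi)$ exists and equals
\[
\bigl(\bP_+^m+\sgn(\psi)\bP_-^m\bigr)\delta_{r(\psi)}.
\]
\end{theorem}

Let us spell out the case $m=1$, writing $r=r(\psi)$. If $\sgn(\psi)=-1$, the ranks $r-1$ and $r+1$ have densities $1-2^{-r}$ and $2^{-r}$. If $\sgn(\psi)=1$, the ranks $r-2$ and $r+2$ have densities
\[
\frac{(1-2^{-r})(1-2^{1-r})}{3}\qquad\text{and}\qquad\frac{1}{6\cdot4^r},
\]
and all other twists have rank $r$. As $m\to\infty$, the distribution in Theorem \ref{tMarkov} tends to the Poonen--Rains distribution conditioned on a parity, by \cite[Proposition 2.4]{KMR2}.

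\begin{corollary}\label{cFermat}
Let $E$ be the Fermat cubic. Among the primes $p\equiv1\bmod24$, the group $\Sel_2(E^p)$ is trivial with density $5/6$ and is $(\Z/2\Z)^2$ with density $1/6$. In the first case, every solution of $x^3+y^3=z^3$ in $\Q(\sqrt p)$ has $xyz=0$.
\end{corollary}

These results rest on an estimate for spins. Let $L$ be a number field of degree $n$, let $\sigma$ be an automorphism of $L$ of order $3$, and let $F$ be its fixed field. Let $S$ be a finite $\sigma$-stable set of places of $L$ containing the archimedean places, those above $2$ and those ramified over $F$. Assume that $\OO_{L,S}$ is a principal ideal domain. Put $L_S=\prod_{v\in S}L_v$. Fix a coset $\omega\in L_S^\times/L_S^{\times2}$ and a non-zero ideal $\fz$ of $\OO_{L,S}$. For a non-zero ideal $\fa$ of $\OO_{L,S}$, define
\begin{equation}\label{eSpin}
[\fa]=
\begin{cases}
\leg{\sigma\alpha}{\fa}\leg{\alpha}{\fz}&\text{if $\fa$ has a generator $\alpha\in\omega$,}\\
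0&\text{otherwise,}
\end{cases}
\end{equation}
using quadratic residue symbols. Lemma \ref{lUnits} shows that the choice of $\alpha$ does not matter.

\begin{theorem}\label{tSpin}
For $X\ge2$ we have
\[
\sum_{\Nm\fP\le X}[\fP]\ll \Nm(\fz)\,X^{1-\frac1{13000n^2}},
\]
where $\fP$ runs over prime ideals and the implied constant depends only on $L$ and $S$.
\end{theorem}

We prove Theorem \ref{tSpin} with Vinogradov's sieve, following the outline of \cite{FIMR}. There, the sums of type I are cut into translates of $\Z$. This gives character sums of length $X^{1/n}$ to moduli of size $X$, which Burgess's bound handles only if $n\le3$. We cut them into translates of $\OO_F$. Each of these contains about $X^{1/3}$ points, whatever the degree, and Burgess's method then applies in $F$. Passing to a subfield in order to reach Burgess's range is a technique of Koymans--Milovic \cite{KM1}, also used by Koymans--Uttenthal \cite{KU}. In those papers the modulus becomes smaller, whereas here the sum becomes longer.

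On the algebraic side, a descent expresses the undetermined Selmer rank as a product of two spins, belonging to a $3$-cycle and a transposition. The spin of an involution is controlled by congruences, as was found in \cite[Section 12]{FIMR}. We give a short proof of the version we need, using trace forms. We do not prove that the Selmer rank fails to be governed by a Chebotarev condition.

\section{Selmer ranks and spin symbols}
The main result of this section is Proposition \ref{pRankSpin}, which relates the Selmer rank to the symbol \eqref{eSpin}.

\subsection{Square classes and reciprocity}
Let $K$ be a number field and let $S$ be a finite set of places containing the archimedean places and those above $2$. We call the elements of $K_S^\times/K_S^{\times2}$ \emph{square classes}. They carry the non-degenerate pairing $(\alpha,\beta)_S=\prod_{v\in S}(\alpha,\beta)_v$. For non-zero $\alpha,\beta\in\OO_{K,S}$, we write $(\alpha/\beta)$ for the quadratic residue symbol modulo $\beta\OO_{K,S}$. Hilbert reciprocity gives
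\begin{equation}\label{eRec}
\leg{\alpha}{\beta}=(\alpha,\beta)_S\leg{\beta}{\alpha}.
\end{equation}

\begin{lemma}\label{lUnits}
Suppose that $\OO_{K,S}$ is a principal ideal domain.
\begin{enumerate}
\item[(1)] An $S$-unit that is a square in $K_S$ is the square of an $S$-unit.
\item[(2)] A prime $\fp\notin S$ has a generator in the square class $\omega$ if and only if $(u/\fp)=(u,\omega)_S$ for all $S$-units $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
If the $S$-unit $u$ is a square in $K_S$, then $K(\sqrt u)/K$ is unramified everywhere and split at $S$. It is therefore trivial by class field theory, which proves (1).

The group $\OO_{K,S}^\times/\OO_{K,S}^{\times2}$ has dimension $|S|$, and the group of square classes has dimension $2|S|$. By (1) and \eqref{eRec}, the former embeds in the latter as its own annihilator. If $\pi$ generates $\fp$, then $(u/\fp)=(u,\pi)_S$. So the condition in (2) says that $\pi\omega$ is the square class of an $S$-unit.
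\end{proof}

\subsection{Changing one local condition}
Write $E:y^2=(x-e_1)(x-e_2)(x-e_3)$. Put $L=k(e_1,e_2,e_3)$ and $G=\Gal(L/k)\subseteq S_3$, and let $S$ be the set of places of $L$ above $\Sigma$. In the rest of this section we assume:
\begin{equation}\label{eLarge}
\begin{gathered}
\OO_{k,\Sigma}\text{ and }\OO_{L,S}\text{ are principal ideal domains,}\\
e_i\in\OO_{L,S},\qquad e_i-e_j\in\OO_{L,S}^\times\quad(i\ne j).
\end{gathered}
\end{equation}
These conditions hold once $\Sigma$ is large enough, and they persist when $\Sigma$ grows. Define
\[
k_1=k\Bigl(\sqrt{\OO_{k,\Sigma}^\times}\Bigr),\qquad \Omega=L\Bigl(\sqrt{\OO_{L,S}^\times}\Bigr).
\]
Let $\PP_\psi$ be the set of primes $\fp\notin\Sigma$ with a generator $d\in\psi$. By Lemma \ref{lUnits}, the map $\fp\mapsto d$ is a bijection from $\PP_\psi$ to $\DD_1(\psi)$. The same lemma shows that $\PP_\psi$ is a single Frobenius class of $k_1/k$, of density $2^{-|\Sigma|}$, and that $(\Delta/\fp)=\sgn(\psi)$ for $\fp\in\PP_\psi$.

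Let $A$ be the cubic $k$-algebra of triples $(c_1,c_2,c_3)\in L^3$ with $g(c_i)=c_{g(i)}$ for all $g\in G$. Pairing with the points $(e_i,0)$ gives the usual identification
\[
H^1(k,E[2])=\ker\bigl(A^\times/A^{\times2}\to k^\times/k^{\times2}\bigr),
\]
and likewise over each completion. A class is unramified at $v\notin\Sigma$ exactly when all $c_i$ have even valuation above $v$. In particular, classes unramified outside $\Sigma$ are inflated from $\Gal(\Omega/k)$. The Kummer map of $E^d:y^2=\prod_i(x-de_i)$ is $(x,y)\mapsto(x-de_i)_i$, and it sends $(de_1,0)$ to
\begin{equation}\label{eTorsion}
\bigl((e_1-e_2)(e_1-e_3),\ d(e_1-e_2),\ d(e_1-e_3)\bigr).
\end{equation}

We use the following facts from \cite[Section 4]{PR} and \cite[Sections 2 and 5]{KMR1}. Each $H^1(k_v,E[2])$ carries an $\F_2$-valued quadratic form $Q_v$ whose bilinear form is the Tate pairing, and $\sum_vQ_v$ vanishes on global classes. The Kummer image of every quadratic twist of $E$ over $k_v$ is Lagrangian, meaning that it has half the dimension and $Q_v$ vanishes on it. Any three Lagrangians in a space of dimension $2w$ satisfy
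\begin{equation}\label{eParity}
\dim(R\cap U)+\dim(U\cap W)+\dim(W\cap R)\equiv w\bmod2.
\end{equation}

Fix a prime $\fp\notin\Sigma$. Put $w(\fp)=\dim E(k_\fp)[2]$, and let $t(\fp)$ be the dimension of the image of $\Sel_\psi$ in $H^1(k_\fp,E[2])$. Both depend only on the Frobenius class of $\fp$ in $\Omega/k$. We call $\fp$ \emph{critical} if $w(\fp)=2$ and $t(\fp)=0$. Let $\Sel_\psi^\fp$ be the group obtained from $\Sel_\psi$ by dropping the local condition at $\fp$. The first part of the next lemma is known; see \cite{MR} and \cite[Section 7]{KMR2}.

\begin{lemma}\label{lChange}
Let $\pi$ be a uniformizer of $k_\fp$, and let $\psi^+$ be the extension of $\psi$ to $\Sigma\cup\{\fp\}$ with component $\pi$ at $\fp$.
\begin{enumerate}
\item[(1)] If $\fp$ is not critical, then $r(\psi^+)=r(\psi)+w(\fp)-2t(\fp)$.
\item[(2)] Let $\fp$ be critical and let $\fP$ be a prime of $L$ above it. There is a class $c\in\Sel_\psi^\fp$ whose valuations at $\fP$ are $(0,1,1)$ modulo $2$. For any such class, $r(\psi^+)=r(\psi)+2$ if $c_2/(\pi(e_1-e_2))$ is a square in $L_\fP=k_\fp$, and $r(\psi^+)=r(\psi)$ otherwise.
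\end{enumerate}
\end{lemma}

\begin{proof}
Write $w=w(\fp)$ and $t=t(\fp)$. In the $2w$-dimensional space $H^1(k_\fp,E[2])$, let $U$ be the unramified subspace, $W$ the Kummer image of $E^\pi$, and $R$ the image of $\Sel_\psi^\fp$. The spaces $U$ and $W$ are Lagrangian, and $U\cap W=0$ by \cite[Lemma 2.11]{MR}. Poitou--Tate duality gives $R=R^\perp$. The relation $\sum_vQ_v=0$ shows that $Q_\fp$ vanishes on $R$, so $R$ is Lagrangian too.

We have $t=\dim(R\cap U)$. Putting $t'=\dim(R\cap W)$, we get
\[
r(\psi^+)=r(\psi)-t+t',\qquad t+t'\le w,\qquad t+t'\equiv w\bmod2,
\]
the last by \eqref{eParity}. As $w\le2$, this forces $t'=w-t$ unless $\fp$ is critical. This proves (1).

If $\fp$ is critical, then $t'\in\{0,2\}$ and $R$ is a complement of $U$. The latter gives the existence of $c$. Let $y\in W$ be the class \eqref{eTorsion} with $d=\pi$. Then $u=c/y$ lies in $U$. Since $Q_\fp$ vanishes at $c$, $y$ and $u$, the classes $y$ and $u$ are orthogonal. Their Tate pairing is $(y_1,u_2)_\fp(y_2,u_1)_\fp$, so $u_1$ is a square. Thus $u$ is trivial exactly when $u_2$ is a square.

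If $u$ is trivial, then $R\cap W\ne0$ and $t'=2$. Conversely, if $t'=2$, then $R=W$ and $u\in R\cap U=0$.
\end{proof}

\subsection{The rank at a critical prime}
We first remove the contribution of a transposition by lowering its spin to the fixed field.

\begin{lemma}\label{lInvolution}
Suppose that $\tau=(12)$ belongs to $G$. Let $\fP=\alpha\OO_{L,S}$ be a prime of degree one over $k$. Then $(\tau\alpha/\fP)$ depends only on the square class of $\alpha$ in $L_S$.
\end{lemma}

\begin{proof}
Let $K$ be the fixed field of $\tau$, and write $S$ also for its places above $\Sigma$. Put
\[
D=(e_1-e_2)^2,\qquad a=\alpha+\tau\alpha,\qquad b=\frac{\alpha-\tau\alpha}{e_1-e_2},\qquad \nu=\alpha\cdot\tau\alpha.
\]
These lie in $\OO_{K,S}$, the element $D$ is a unit, and $4\nu=a^2-Db^2$. The element $\nu$ generates the prime of $K$ below $\fP$, which has the same residue field. Since $a\equiv\tau\alpha\not\equiv0\bmod\fP$, the element $a$ is non-zero and coprime to $\nu$, hence also to $b$. Two applications of \eqref{eRec} in $K$ give
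\[
\leg{\tau\alpha}{\fP}=\leg{a}{\nu}_K=(a,\nu)_S\leg{-D}{a}_K=(a,-D\nu)_S.
\]
The binary quadratic form $x\mapsto\mathrm{Tr}_{L/K}(\alpha x^2)$ represents $a$ and has determinant $4D\nu$ in the basis $1,e_1-e_2$. It is therefore isometric to $\langle a,aD\nu\rangle$, and its Hasse invariant at $v$ is $(a,-D\nu)_v$. Its isometry class over $K_v$ is unchanged when $\alpha$ is multiplied by a square in $(L\otimes_KK_v)^\times$. The lemma follows.
\end{proof}

\begin{proposition}\label{pRankSpin}
Fix a square class $\omega$ of $L_S$. Consider the primes $\fP=\alpha\OO_{L,S}$ of degree one over $k$ with $\alpha\in\omega$. Either none or all of them lie above critical primes in $\PP_\psi$. In the second case, let $d\in\DD_1(\psi)$ correspond to the prime below $\fP$.
\begin{enumerate}
\item[(1)] If $3\nmid|G|$, then $\dim\Sel_2(E^d)$ is independent of $\fP$.
\item[(2)] If $\sigma=(123)$ belongs to $G$, there is a sign $\kappa(\omega)$ such that
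\[
\dim\Sel_2(E^d)=r(\psi)+1+\kappa(\omega)\leg{\sigma\alpha}{\fP}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{lUnits}, all these primes have the same Frobenius element in $\Omega/L$. As $k_1\subseteq\Omega$, this proves the first assertion. Assume that we are in the second case.

Define a homomorphism $\Theta:L^\times\to A^\times$ by
\[
\Theta(\beta)_i=\prod_{\substack{g\in G\\ g(1)\ne i}}g\beta.
\]
The product of its three coordinates is $\Nm_{L/k}(\beta)^2$, so $\Theta(\beta)$ defines a class in $H^1(k,E[2])$. The same formula makes sense after tensoring with $k_v$. Hence the restrictions of $\Theta(\alpha)$ to the places in $\Sigma$ depend only on $\omega$. Moreover, $\Theta(\alpha)$ has valuations $(0,1,1)$ at $\fP$, and outside $\Sigma$ it ramifies only at the prime $\fp$ below $\fP$.

Choose one of our primes, say $\fP_0=\alpha_0\OO_{L,S}$, and a class $c$ for it as in Lemma \ref{lChange}(2). Then $z=c/\Theta(\alpha_0)$ is unramified outside $\Sigma$. For each of our primes $\fP$, the class $z\Theta(\alpha)$ agrees with $c$ at all places in $\Sigma$. It therefore belongs to $\Sel_\psi^\fp$, and we may use it in Lemma \ref{lChange}(2).

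Similarly, $d=u\Nm_{L/k}(\alpha)$ for a $\Sigma$-unit $u$ depending only on $\omega$. Taking $\pi=d$ in Lemma \ref{lChange} gives $\Sel_{\psi^+}=\Sel_2(E^d)$. Modulo squares,
\[
\frac{z_2\Theta(\alpha)_2}{d(e_1-e_2)}=\eta\prod_{\substack{g\in G\\ g(1)=2}}g\alpha,
\]
where $\eta$ is an $S$-unit independent of $\fP$. Since $(\eta/\fP)=(\eta,\omega)_S$, we obtain
\[
\dim\Sel_2(E^d)=r(\psi)+1+(\eta,\omega)_S\prod_{\substack{g\in G\\ g(1)=2}}\leg{g\alpha}{\fP}.
\]
The only permutations sending $1$ to $2$ are $(12)$ and $(123)$. The factor belonging to $(12)$, if present, is constant by Lemma \ref{lInvolution}.
\end{proof}

\subsection{Frobenius statistics}
Assume that $3$ divides $|G|$, and put $r=r(\psi)$. Evaluation of cocycles gives a $G$-equivariant homomorphism
\[
\Gal(\Omega/L)\longrightarrow\Hom(\Sel_\psi,E[2]).
\]
Let $\Gamma$ be its image. For $\gamma\in\Gal(\Omega/k)$, let $w(\gamma)$ be the dimension of $E[2]/(\gamma-1)E[2]$, and let $t(\gamma)$ be the rank of the map $c\mapsto c(\gamma)$ from $\Sel_\psi$ to this quotient. If $\gamma$ is a Frobenius element at $\fp$, these are $w(\fp)$ and $t(\fp)$.

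\begin{lemma}\label{lStats}
Let $\gamma$ be uniformly distributed in a coset of $\Gal(\Omega/k_1)$.
\begin{enumerate}
\item[(1)] If $\gamma$ moves $\sqrt\Delta$, then $w(\gamma)=1$, and $t(\gamma)=0$ with probability $2^{-r}$.
\item[(2)] Otherwise $w(\gamma)$ equals $0$ or $2$, with probabilities $2/3$ and $1/3$. Given $w(\gamma)=2$, the events $t(\gamma)=0$ and $t(\gamma)=2$ have probabilities $|\Gamma|^{-1}$ and $1-3\cdot2^{-r}+2|\Gamma|^{-1}$.
\item[(3)] If $G=S_3$, then $|\Gamma|=4^r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda:E[2]\to\F_2$ be a non-zero linear map. We claim that composition with $\lambda$ maps $\Gamma$ onto $\Hom(\Sel_\psi,\F_2)$. If not, some non-zero $c\in\Sel_\psi$ maps $\Gal(\Omega/L)$ into $\ker\lambda$. The image is a $G$-submodule, and $E[2]$ is irreducible, so the image is zero. This contradicts $H^1(G,E[2])=0$ and proves the claim.

The group algebra $\F_2[S_3]$ maps onto $\mathrm{End}(E[2])$. So if $G=S_3$, then $\Gamma=\Gamma_0\otimes E[2]$ for a subspace $\Gamma_0$ of $\Hom(\Sel_\psi,\F_2)$. The claim now gives (3).

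The group $G$ acts trivially on $\Gal(Lk_1/L)$, while $\Gamma$ has no non-zero quotient with trivial action. Thus $\Gal(\Omega/Lk_1)$ still maps onto $\Gamma$. Since $L\cap k_1=k(\sqrt\Delta)$, the restriction of $\gamma$ to $L$ is uniform in a coset of $A_3$. This gives the statements about $w(\gamma)$. Given that restriction, $\gamma$ is uniform in a coset of $\Gal(\Omega/Lk_1)$.

If the restriction is a transposition, the claim shows that $c\mapsto c(\gamma)$ induces a uniformly distributed linear functional, which proves (1). If it is trivial, then $c\mapsto c(\gamma)$ is uniform in $\Gamma$. By the claim, its image lies in any given line of $E[2]$ with probability $2^{-r}$. Inclusion--exclusion over the three lines proves (2).
\end{proof}

\section{Analytic prerequisites}
Except in Subsection \ref{ssCheb}, we work in the setting of Theorem \ref{tSpin} until the end of Section \ref{sTypeII}. Write $h=[F:\Q]$, so that $n=3h$. We identify ideals of $\OO_{L,S}$ with ideals of $\OO_L$ prime to $S$, and put $[\fa]=0$ for all other ideals of $\OO_L$. Implied constants may depend on $L$, $S$ and a small $\epsilon>0$, but not on $\fz$.

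We write $\|\cdot\|$ for the maximum norm with respect to a fixed integral basis. The following standard estimates in a fixed number field will be called the \emph{divisor bounds}. There are $O(N^\epsilon)$ ideals of norm $N$, each of them has $O(N^\epsilon)$ divisors, and a non-zero ideal has $O(Y^\epsilon)$ generators $\alpha$ with $\|\alpha\|\le Y$.

\subsection{A fundamental domain}
Let $\II_\omega$ be the set of ideals of $\OO_{L,S}$ with a generator in $\omega$.

\begin{lemma}\label{lDomain}
There exist a bounded set $\mathcal R\subseteq L\otimes\R$ with $(n-1)$-Lipschitz parametrizable boundary, a positive integer $f$ divisible by all finite primes in $S$, and finitely many pairs $(\nu_j,c_j)\in\OO_L\times\R_{>0}$ with the following property. The sets
\[
(\nu_j+f\OO_L)\cap(c_jX)^{1/n}\mathcal R
\]
are disjoint and contained in $\omega$. The map $\alpha\mapsto\alpha\OO_{L,S}$ sends their union onto $\{\fa\in\II_\omega:\Nm\fa\le X\}$, and all its fibres have the same size, independent of $X$.
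\end{lemma}

\begin{proof}
Let $S_0$ be the set of finite places in $S$. The valuation vectors of squares of $S$-units form a subgroup of finite index in $\Z^{S_0}$. Choose coset representatives with non-negative entries. Each $\fa\in\II_\omega$ has a generator $\alpha\in\OO_L\cap\omega$ whose valuation vector is one of these representatives. By Lemma \ref{lUnits}, this generator is unique up to $\OO_L^{\times2}$.

For suitable $f$, the conditions imposed on $\alpha$ at $S_0$ describe a union of residue classes modulo $f$. On each class the ratio $|\Nm\alpha|/\Nm\fa$ is a constant $c_j$. Now fix a torsion-free subgroup of finite index in $\OO_L^{\times2}$. It acts on the elements of $(L\otimes\R)^\times$ with the signs prescribed by $\omega$. By \cite[Chapter VI, \S3]{Lang}, this action has a fundamental cone whose part of absolute norm at most $1$ is bounded and has Lipschitz parametrizable boundary. Take this part as $\mathcal R$.
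\end{proof}

\subsection{Burgess's method in the fixed field}
Choose an integral basis $\eta_1=1,\eta_2,\dots,\eta_h$ of $F$. For a positive integer $H$, put
\[
B(H)=\{x_1\eta_1+\dots+x_h\eta_h:\ x_i\in\Z,\ 1\le x_i\le H\}.
\]
Extensions of Burgess's method to number fields are classical; see for instance \cite{Hinz}. We prove the version that we need. Its input is Burgess's moment estimate \cite{Burgess}: for odd squarefree $q>1$ and positive integers $s$ and $J\le q$,
\begin{equation}\label{eMoment}
\sum_{z\bmod q}\Biggl|\sum_{y=1}^J\leg{z+y}{q}\Biggr|^{2s}\ll_{s,\epsilon}q^\epsilon\bigl(qJ^s+q^{1/2}J^{2s}\bigr).
\end{equation}

\begin{lemma}\label{lBurgess}
Let $q$ be odd and squarefree, and let $\ell:\OO_F\to\Z/q\Z$ be a ring homomorphism. Suppose that $q^{3/10}\ll H^h\le q^{1/2}$. Then, uniformly in $b\in\Z/q\Z$,
\[
\sum_{x\in B(H)}\leg{b+\ell(x)}{q}\ll H^hq^{-\frac1{1000h}}.
\]
\end{lemma}

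\begin{proof}
We may assume that $q$ is large. Put
\[
J=\lfloor q^{1/(50h)}\rfloor,\qquad H_1=\lfloor H/J^2\rfloor,\qquad s=25h.
\]
Let $\mathcal A$ be the set of $a\in B(H_1)$ for which $\ell(a)$ is invertible. Since $\ell(\eta_1)=1$, M\"obius inversion in the first coordinate gives $|\mathcal A|\gg H_1^hq^{-\epsilon}$. Hence
\[
V:=|\mathcal A|H^h\gg q^{0.56-\epsilon}.
\]
Translating $B(H)$ by $ay$, with $a\in\mathcal A$ and $1\le y\le J$, changes our sum by $O(H^h/J)$. After averaging over $a$ and $y$, its absolute value is therefore at most
\begin{equation}\label{eShift}
\frac1{|\mathcal A|J}\sum_{z\bmod q}\rho(z)\Biggl|\sum_{y=1}^J\leg{z+y}{q}\Biggr|+O(H^h/J).
\end{equation}
Here $\rho(z)$ counts the pairs $(x,a)\in B(H)\times\mathcal A$ with $b+\ell(x)=z\ell(a)$, so $\sum_z\rho(z)=V$.

The sum $\sum_z\rho(z)^2$ counts the quadruples with $\ell(xa'-x'a)=b\ell(a-a')$. For fixed $a$ and $a'$, the difference $(u,u')$ of two solutions $(x,x')$ satisfies $ua'-u'a\in\ker\ell$. The ideal $\ker\ell$ has norm $q$, whereas
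\[
|\Nm_{F/\Q}(ua'-u'a)|\ll(HH_1)^h\le qJ^{-2h}.
\]
Thus $ua'=u'a$. If $u=0$, then $u'=0$. If $u\ne0$, the divisor bounds leave $O(q^\epsilon)$ choices of $(u',a)$ for each $(u,a')$. It follows that
\[
\sum_z\rho(z)^2\ll H_1^{2h}+(HH_1)^hq^\epsilon\ll Vq^{2\epsilon}.
\]
As $J^s\asymp q^{1/2}$, H\"older's inequality and \eqref{eMoment} bound the first term of \eqref{eShift} by a constant times
\[
\frac{V^{1-1/s}(Vq^{2\epsilon})^{1/(2s)}(q^{1/2+\epsilon}J^{2s})^{1/(2s)}}{|\mathcal A|J}
=H^h\Bigl(\frac{q^{1/2+3\epsilon}}{V}\Bigr)^{1/(2s)}\ll H^hq^{-0.05/(50h)}.
\]
The second term of \eqref{eShift} is smaller.
\end{proof}

\subsection{A uniform Chebotarev theorem}\label{ssCheb}
This subsection is needed only for Theorem \ref{tMarkov} with $m\ge2$. Fix $E$ and $\Sigma$ satisfying \eqref{eLarge}. For a finite set $T$ of primes outside $\Sigma$, let $\Omega_T$ be the field $\Omega$ attached to $\Sigma\cup T$.

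\begin{lemma}\label{lCheb}
Fix $m$. For each $Y\ge3$ there is a prime $\fq(Y)$ with the following property. Let $T$ consist of at most $m$ primes of norm at most $Y$, none equal to $\fq(Y)$. For each conjugacy class $C$ of $\Gal(\Omega_T/k)$, the number of primes of norm at most $x$ with Frobenius class $C$ is
\[
(1+o(1))\frac{|C|}{[\Omega_T:k]}\Li(x)
\]
as $\log x/\log Y\to\infty$, uniformly in $T$.
\end{lemma}

\begin{proof}
The field $\Omega_T$ has bounded degree and is unramified over $k$ outside $\Sigma\cup T$, so its discriminant is $Y^{O(1)}$. The theorem of Thorner--Zaman \cite{TZ} gives the stated formula with $\Li(x)$ replaced by $\Li(x)+O(\Li(x^\beta))$. Here $\beta$ is the exceptional zero of $\zeta_{\Omega_T}$, which is real and simple, and the extra term is absent if there is no such zero.

By Stark \cite[Theorem 3]{Stark}, $\beta$ is a zero of $L(s,\chi)$ for a character $\chi$ of $\Gal(\Omega_T/k)$ of order at most $2$. The conductor of $\chi$ has norm $O(Y^m)$. By the Landau--Page theorem over $k$, there is a constant $c>0$ such that at most one real character of this size has a zero exceeding $1-c/\log Y$. Only finitely many real characters are unramified outside $\Sigma$. After decreasing $c$, we may thus assume that the exceptional character, if it exists, ramifies at some prime outside $\Sigma$. Let $\fq(Y)$ be such a prime, and choose it arbitrarily otherwise. If $\fq(Y)\notin T$, then $x^{\beta-1}\le\exp(-c\log x/\log Y)=o(1)$.
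\end{proof}

\subsection{Vinogradov's sieve}
The next two propositions are proved in Sections \ref{sTypeI} and \ref{sTypeII}.

\begin{proposition}\label{pTypeI}
For all non-zero ideals $\fm$ and all $X\ge2$,
\[
\sum_{\substack{\Nm\fa\le X\\ \fm\mid\fa}}[\fa]\ll\Nm(\fz)X^{1-\frac1{1000n}}.
\]
\end{proposition}

\begin{proposition}\label{pTypeII}
For all $M,N\ge2$ and all complex numbers $v_\fa,w_\fb$ of absolute value at most $1$,
\[
\sum_{\Nm\fa\le M}\sum_{\Nm\fb\le N}v_\fa w_\fb[\fa\fb]\ll(M+N)^{\frac1{6n}}(MN)^{1-\frac1{6n}+\epsilon}.
\]
\end{proposition}

We combine them by \cite[Proposition 5.2]{FIMR}, which says the following. Let $(a_\fa)$ be a sequence bounded by $1$, indexed by the ideals of a number field, and let $0<\vartheta,\theta<1$. Suppose that its sums of the first kind above are $O(X^{1-\vartheta+\epsilon})$ and its sums of the second kind are $O((M+N)^\theta(MN)^{1-\theta+\epsilon})$. Then
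\begin{equation}\label{eSieve}
\sum_{\Nm\fa\le X}a_\fa\Lambda(\fa)\ll X^{1-\frac{\vartheta\theta}{2+\theta}+\epsilon}.
\end{equation}
The implied constant depends on the sequence only through the constants in these two hypotheses.

\section{Sums of type I}\label{sTypeI}
We prove Proposition \ref{pTypeI}, assuming as we may that $X$ is large and $\fm$ is prime to $S$. Put
\[
Z=X^{1/(100h)},\qquad H=\lfloor X^{3/(10h)}\rfloor.
\]
If $\Nm(\fm\fz)>Z$, the trivial bound $O(X/\Nm\fm)$ is enough. So let $\Nm(\fm\fz)\le Z$. By Lemma \ref{lDomain}, it suffices to estimate
\[
\mathcal S=\sum_{\substack{\alpha\in\mathcal R_X\cap\fm\\ \alpha\equiv\nu\bmod f}}\leg{\sigma\alpha}{\alpha}\leg{\alpha}{\fz},
\qquad \mathcal R_X=(cX)^{1/n}\mathcal R,
\]
where $(\nu,c)$ is one of the pairs in that lemma. All $\alpha$ in this sum belong to $\omega$.

Write $\xi=\sigma\alpha-\alpha$. If $\xi\ne0$, then \eqref{eRec} shows that the summand equals
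\begin{equation}\label{ePhi}
\Phi(\alpha):=(\xi,\omega)_S\leg{\alpha}{\xi}\leg{\alpha}{\fz}.
\end{equation}
We use this formula to define $\Phi$ on all of $\OO_L\setminus\OO_F$. The element $\xi$ is constant on each coset of $\OO_F$.

For $\xi\ne0$, let $g(\xi)$ be the squarefull part of $|\Nm\xi|$. Call $\xi$ \emph{good} if
\[
|\Nm\xi|\ge X^{0.63}\qquad\text{and}\qquad g(\xi)\le Z.
\]
We first discard the other values. Every $\xi$ that occurs has $\|\xi\|\ll X^{1/n}$. It arises from $O(X^{1/3})$ elements $\alpha$, because these lie in a single coset of $\OO_F$. By the divisor bounds, $O(X^{0.63+\epsilon})$ values of $\xi$ have $|\Nm\xi|<X^{0.63}$. Their contribution to $\mathcal S$ is $O(X^{0.97})$.

Next suppose that $g(\xi)=g>Z$. Then $g\ll X$, and $\xi$ lies in one of the $O(g^\epsilon)$ ideals of $\OO_L$ of norm $g$. Distinct elements of such an ideal are at distance $\gg g^{1/n}$. Moreover, $\xi$ lies in the real subspace $\mathrm{Tr}_{L/F}=0$, which has dimension $2h$. A packing argument in this subspace leaves $O((X/g)^{2/3})$ values of $\xi$ for each ideal. Their total contribution is
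\[
\ll X^{1/3}\sum_{\substack{g>Z\\ g\text{ squarefull}}}g^\epsilon(X/g)^{2/3}\ll XZ^{-1/6+\epsilon}\ll X^{1-\frac1{200n}+\epsilon}.
\]

Let $\mathcal C$ be the set of all $\alpha\in\fm$ with $\alpha\equiv\nu\bmod f$ and $\xi$ good. For $\alpha\in\mathcal C$, put
\[
M(\xi)=f\,\Nm(\fm\fz)\,g(\xi)\ll Z^2.
\]
For each $x\in B(H)$, the map $\alpha\mapsto\alpha+M(\xi)x$ preserves $\xi$ and permutes $\mathcal C$. It moves points by $O(Z^2H)$. The number of lattice points within this distance of the boundary of $\mathcal R_X$ is
\[
\ll X^{1-1/n}Z^2H\ll X^{1-\frac1{25n}}.
\]
Averaging over $x$, we conclude that
\begin{equation}\label{eAverage}
\mathcal S=\sum_{\alpha\in\mathcal C\cap\mathcal R_X}\frac1{H^h}\sum_{x\in B(H)}\Phi(\alpha+M(\xi)x)+O\bigl(X^{1-\frac1{200n}+\epsilon}\bigr).
\end{equation}

Fix $\alpha$ in the outer sum and write $M=M(\xi)$. Let $q$ be the largest divisor of $|\Nm\xi|$ coprime to $M$. It is odd and squarefree, and
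\[
X^{0.61}\ll|\Nm\xi|/M\le q\ll X.
\]
Factor $\xi\OO_L=\fq\mathfrak g$, where $\Nm\fq=q$ and every prime factor of $\mathfrak g$ divides $M$. In $\Phi(\alpha+Mx)$, the residue symbols at the primes dividing $\mathfrak g\fz$ do not depend on $x$.

Since $q$ is squarefree, $\OO_L/\fq$ is isomorphic to $\Z/q\Z$, and the residue symbol modulo $\fq$ becomes the Jacobi symbol. Let $\ell:\OO_F\to\Z/q\Z$ be the induced homomorphism. As $M$ is invertible modulo $q$, there is a residue class $b$ with
\[
\Biggl|\sum_{x\in B(H)}\Phi(\alpha+Mx)\Biggr|\le\Biggl|\sum_{x\in B(H)}\leg{b+\ell(x)}{q}\Biggr|.
\]
Our bounds for $q$ give $q^{3/10}\ll H^h\le q^{1/2}$. By Lemma \ref{lBurgess}, the right-hand side is
\[
\ll H^hX^{-0.61/(1000h)}\ll H^hX^{-\frac1{1000n}}.
\]
Inserting this into \eqref{eAverage} proves Proposition \ref{pTypeI}.

\section{Sums of type II}\label{sTypeII}
We prove Proposition \ref{pTypeII} by the method of \cite{FIMR}. By symmetry we may assume that $M\le N$. After splitting the sum into $O(1)$ pieces, we may also assume that $\fa\in\II_{\omega_1}$ for a fixed square class $\omega_1$. Then $\fa\fb\in\II_\omega$ if and only if $\fb\in\II_{\omega_2}$, where $\omega_2=\omega\omega_1$.

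Choose a generator $\alpha\in\omega_1$ of each $\fa$. By Lemma \ref{lDomain}, we can choose a generator $\beta\in\OO_L\cap\omega_2$ of each $\fb$ with $\|\beta\|\ll N^{1/n}$. Multiplicativity, Galois invariance and \eqref{eRec} give
\[
\leg{\sigma(\alpha\beta)}{\alpha\beta}
=(\sigma\omega_1,\omega_2)_S\leg{\sigma\alpha}{\alpha}\leg{\sigma\beta}{\beta}\chi_\fa(\beta),
\qquad
\chi_\fa(\beta):=\leg{\beta}{\sigma(\fa)\sigma^2(\fa)}.
\]
We absorb into the coefficients all factors that involve only one variable, including the symbols modulo $\fz$. It remains to bound
\[
\mathcal B=\sum_\fa\sum_\beta v_\fa w_\beta\chi_\fa(\beta).
\]

Put $j=3n$. By H\"older's inequality, there are complex numbers $v'_\fa$ of absolute value $1$ such that
\[
|\mathcal B|^j\ll M^{j-1}\sum_\fa v'_\fa\Bigl(\sum_\beta w_\beta\chi_\fa(\beta)\Bigr)^j
=M^{j-1}\sum_\gamma w'_\gamma\sum_\fa v'_\fa\chi_\fa(\gamma).
\]
Here $\gamma\in\OO_L$ satisfies $\|\gamma\|\le Y$ for some $Y\asymp N^3$, and $w'_\gamma\ll N^\epsilon$ by the divisor bounds. The Cauchy--Schwarz inequality yields
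\begin{equation}\label{eCS}
|\mathcal B|^j\ll M^{j-1}N^\epsilon Y^{n/2}\Biggl(\sum_{\fa,\fa'}\Biggl|\sum_{\|\gamma\|\le Y}\chi_{\fa\fa'}(\gamma)\Biggr|\Biggr)^{1/2}.
\end{equation}

Write $\fc=\fa\fa'$. There are $O(M^{1+\epsilon})$ pairs for which $\Nm\fc$ is squarefull, and for them we bound the inner sum trivially.

For any other pair, some rational prime $p$ divides $\Nm\fc$ exactly once. The part of $\fc$ above $p$ is then a single prime $\fP$ of norm $p$. It is unramified over $F$, so $\sigma\fP\ne\sigma^2\fP$. Hence $\sigma\fP$ divides $\sigma(\fc)\sigma^2(\fc)$ exactly once, and $\chi_\fc$ is a non-principal character. It is periodic modulo the rational integer $\Nm\fc\le M^2$. Removing complete boxes of side $\Nm\fc$ bounds the inner sum by $O(Y^{n-1}M^2)=O(Y^n/M)$.

The sum over $\fa,\fa'$ in \eqref{eCS} is therefore $O(M^{1+\epsilon}Y^n)$. Since $Y^n\asymp N^j$, we obtain
\[
|\mathcal B|\ll M^{-\frac1{6n}}(MN)^{1+\epsilon},
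\]
which proves Proposition \ref{pTypeII}.

\section{Proof of main theorems}

\subsection{Proof of Theorem \ref{tSpin}}
Apply \eqref{eSieve} to $a_\fa=[\fa]/\Nm\fz$, with $\vartheta=1/(1000n)$ and $\theta=1/(6n)$. Propositions \ref{pTypeI} and \ref{pTypeII} give the hypotheses uniformly in $\fz$, and
\[
\frac{\vartheta\theta}{2+\theta}=\frac1{1000n(12n+1)}>\frac1{13000n^2}.
\]
The theorem follows on discarding higher prime powers and summing by parts.

\subsection{Proof of Theorem \ref{tExist}}\label{ssExist}
We are free to enlarge $\Sigma$. Apart from the twists ramified at one of the added primes, which have density zero, this partitions $\DD_m(\psi)$ into finitely many families $\DD_m(\psi')$. The new components of $\psi'$ are unramified, so $\Sel_{\psi'}=\Sel_\psi$ and $\sgn(\psi')=\sgn(\psi)$. The proofs below show that these families have asymptotically equal size. For Theorems \ref{tExist} and \ref{tMarkov} we may therefore assume \eqref{eLarge}.

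For a non-critical $\fp\in\PP_\psi$, Lemma \ref{lChange}(1) expresses the Selmer rank in terms of the Frobenius class of $\fp$ in $\Omega/k$. If $3\nmid|G|$, the same holds for critical primes, by Proposition \ref{pRankSpin}(1) and Lemma \ref{lUnits}(2). In that case the Chebotarev density theorem completes the proof.

Now let $3$ divide $|G|$. We prove a uniform estimate that will also be used in the next subsection. Let $T$ be a set of at most $m$ primes outside $\Sigma$, let $\Nm T$ be the product of their norms, and let $\phi$ be an extension of $\psi$ to $\Sigma\cup T$. With $n=[L:\Q]$, we claim that
\begin{equation}\label{eHalf}
\sum_{\substack{\fp\in\PP_\phi\text{ critical}\\ \Nm\fp\le x}}\bigl(\dim\Sel_2(E^d)-r(\phi)-1\bigr)\ll_m(\Nm T)^6x^{1-\frac1{13000n^2}},
\end{equation}
where $d\in\DD_1(\phi)$ corresponds to $\fp$.

Multiply the sum by $|G|$ and write it as a sum over the primes $\fP$ of $L$ above $\fp$. Split these into finitely many sets $\II_\omega$, formed with the original set $S$, and choose generators $\alpha\in\omega$. The square class of $\alpha$ at the places above $\Sigma\cup T$ is determined by $\omega$ and by the at most $6m$ symbols $(\alpha/\mathfrak Q)$ with $\mathfrak Q$ above $T$.

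By Proposition \ref{pRankSpin} for $\Sigma\cup T$, the summand, extended by zero to the other primes of degree one, is $(\sigma\alpha/\fP)$ times a bounded function of these symbols. Expand this function in characters. We get $O_m(1)$ sums as in Theorem \ref{tSpin}, each with $\Nm\fz\le(\Nm T)^6$. Primes above $T$ and primes of higher degree contribute $O_m(x^{1/2})$. This proves \eqref{eHalf}.

Take $T$ empty. Each summand in \eqref{eHalf} is $\pm1$, so the ranks $r(\psi)$ and $r(\psi)+2$ each occur for half of the critical primes. Together with the Chebotarev density theorem, this gives the existence and rationality of all the densities. Finally, when $k=\Q$, the positive primes outside $\Sigma$ form a finite union of families $\DD_1(\psi)$. This proves Theorem \ref{tExist}.

Lemma \ref{lStats} also gives the values whenever $E(k)[2]=0$. Write $r=r(\psi)$. If $\sgn(\psi)=-1$, the distribution is $\bM\delta_r$. If $\sgn(\psi)=1$, the ranks $r-2$ and $r+2$ have densities
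\begin{equation}\label{eValues}
\frac13\Bigl(1-\frac3{2^r}+\frac2{|\Gamma|}\Bigr)\qquad\text{and}\qquad\frac1{6|\Gamma|},
\end{equation}
and the remaining twists have rank $r$.

\subsection{Proof of Theorem \ref{tMarkov}}
For a finite set $T$ of primes outside $\Sigma$, let $\Psi(T)$ be the set of the $2^{|T|}$ extensions of $\psi$ whose components at $T$ have odd valuation. For $\phi\in\Psi(T)$, put
\[
\mu_i(\phi)=\bigl(\bP_+^i+\sgn(\phi)\bP_-^i\bigr)\delta_{r(\phi)}.
\]
We have $\bP_+-\bP_-=\bM$ and $\bP_++\bP_-=\frac23+\frac13\bM^2$. By \eqref{eValues} and Lemma \ref{lStats}(3), the distribution of ranks on $\DD_1(\phi)$ is $\mu_1(\phi)$. This is the case $m=1$.

For $m\ge2$ we also use the averaging step of \cite{KMR2}. Let the Frobenius class of $\fp$ be equidistributed in $\Omega_T/k$, and let $\phi^+\in\Psi(T\cup\{\fp\})$ be one of the two extensions of $\phi$, chosen at random. Then $w=w(\fp)$ equals $0,1,2$ with probabilities $1/3,1/2,1/6$, and $\sgn(\phi^+)=(-1)^w\sgn(\phi)$. At a critical prime, Lemma \ref{lChange}(2) shows that exactly one of the two extensions raises the rank. So by Lemmas \ref{lChange} and \ref{lStats}, the distribution of $r(\phi^+)$ given $w$ is $\bM^w\delta_{r(\phi)}$. Consequently
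\begin{equation}\label{eStep}
\text{the average of }\mu_i(\phi^+)\text{ equals }\mu_{i+1}(\phi).
\end{equation}

We now arrange the primes so that these steps can be taken one after another. Fix a large integer $J$ and put $Y_j=\exp((\log X)^{j/J})$. A \emph{pattern} is a sequence of integers $1\le j_1<\dots<j_{m-1}\le J-2$ whose consecutive terms differ by at least $2$. An ideal $\fp_1\cdots\fp_m$ of norm at most $X$ has this pattern if
\[
Y_{j_i}<\Nm\fp_i\le Y_{j_i+1}\quad(i<m),\qquad \Nm\fp_m>X^{1/2}.
\]
By the prime ideal theorem, each pattern accounts for
\[
(1+o(1))\frac X{\log X}\Bigl(\frac{\log\log X}J\Bigr)^{m-1}
\]
ideals. The number of patterns is $(1+O_m(1/J))J^{m-1}/(m-1)!$. By Landau's theorem, the number of all products of $m$ distinct primes with norm at most $X$ is asymptotic to $X(\log\log X)^{m-1}/((m-1)!\log X)$. The ideals without a pattern thus form a proportion $O_m(1/J)+o(1)$. Each ideal belongs to at most one $d\in\DD_m(\psi)$, so it suffices to treat a fixed pattern and then let $J\to\infty$.

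Discard the ideals in which one of $\fp_1,\dots,\fp_{m-1}$ is among the primes $\fq(Y_j)$, $1\le j<J$, of Lemma \ref{lCheb}. They form a proportion $o(1)$. Fix $T=\{\fp_1,\dots,\fp_{m-1}\}$ and put $x=X/\Nm T$. The elements of $\DD_m(\psi)$ ramified at all primes in $T$ form the disjoint union of the families $\DD_1(\phi)$ with $\phi\in\Psi(T)$.

We have $\Nm T=X^{o(1)}$. Lemma \ref{lCheb} therefore shows, uniformly in $T$ and $\phi$, that each of these families has
\[
\bigl(2^{-|\Sigma|-m+1}+o(1)\bigr)\frac{X}{\Nm T\,\log X}
\]
members with $X^{1/2}<\Nm\fp_m\le x$. By the same lemma and \eqref{eHalf}, their ranks have distribution $\mu_1(\phi)+o(1)$.

It remains to average $\mu_1(\phi)$ over $\phi$ and $T$, with weight $1/\Nm T$. We sum over $\fp_{m-1},\dots,\fp_1$ in this order, each time together with the corresponding component of $\phi$. When we reach $\fp_i$, all earlier primes have norm at most $Y_{j_{i-1}+1}$, and
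\[
\frac{\log\Nm\fp_i}{\log Y_{j_{i-1}+1}}\ge(\log X)^{1/J}.
\]
Lemma \ref{lCheb} and partial summation thus give the equidistribution required in \eqref{eStep}, with a uniform error $o(1)$. For $i=1$ the usual Chebotarev theorem suffices. After $m-1$ steps the average is $\mu_m(\psi)+o(1)$, as required.

\subsection{Proof of Corollary \ref{cFermat}}
Take $\Sigma=\{2,3,\infty\}$ and $\psi=1$. Then $\DD_1(\psi)$ is the set of primes $p\equiv1\bmod24$, and $\sgn(\psi)=1$. The $2$-division field of $E$ is $\Q(\sqrt{-3},\sqrt[3]2)$, with Galois group $S_3$. It is classical that $\Sel_2(E)=0$; this is the curve 27A1 of \cite{Cremona}. Theorem \ref{tMarkov} with $m=1$ and $r(\psi)=0$ gives the densities $5/6$ and $1/6$.

Suppose that $\Sel_2(E^p)=0$, so that $E^p(\Q)$ is finite. For a sixth-power-free integer $B$, the curve $y^2=x^3+B$ has non-trivial rational torsion only if $B$ is a square, a cube or $-432$. Taking $B=-432p^3$, we get $E^p(\Q)=0$. If $P\in E(\Q(\sqrt p))$ has conjugate $\overline P$, then $P-\overline P$ corresponds to a point of $E^p(\Q)$. Hence $P$ is rational, and the rational points of the Fermat cubic have $xyz=0$.

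\end{document}
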